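\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\HH{{\mathcal H}}
\newcommand\KK{{\mathcal K}}
\newcommand\PP{{\mathcal P}}
\newcommand\EE{{\mathcal E}}
\newcommand\ul{{\mathrm{ul}}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\ps[2]{\langle #1,#2\rangle}
\let\eps\varepsilon
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\osc}{osc}

\title{Uniform Lipschitz bounds and the optimal transport limit for the quantum multi-marginal Schr\"odinger system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the external potential which gives the ensemble ground state of $N$ electrons in $\R^3$ a prescribed density. It is the multiplier of the multi-marginal Coulomb transport problem regularized by kinetic energy. For positive densities with three bounded logarithmic derivatives, we prove that this potential is bounded, Lipschitz and H\"older stable with respect to the density, uniformly in $\hbar\in(0,1]$. As $\hbar\to0$ it converges uniformly on $\R^3$ to minus the Kantorovich potential, with rate $\sqrt\hbar$ in $L^2_{\rm loc}$, and the forces converge too. This justifies the strong-interaction limit of density functional theory at the level of potentials. Densities with nuclear cusps are also treated.
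\end{abstract}

\medskip

\textbf{MS Classification:} 49Q22, 35J10, 81Q20, 81V70.

\section{Introduction}\label{sec-intro}

Much of what is known about multi-marginal optimal transport comes from regularized problems and their multipliers. For the entropic regularization, the multipliers solve the multi-marginal Schr\"odinger system, whose well-posedness was proved by Carlier and Laborde \cite{CL} through a global inversion argument. Each equation of that system expresses one potential as a soft minimum involving the cost and the other potentials. The potentials therefore inherit the Lipschitz constant of the cost, whatever the regularization parameter, and this leads to their convergence to Kantorovich potentials, see Di Marino and Gerolin \cite{DG} and Nutz and Wiesel \cite{NW}.

\smallskip

In quantum chemistry, one of the applications which motivate \cite{CL}, the regularization is dictated by physics. One minimizes Coulomb repulsion plus $\hbar^2$ times kinetic energy among fermionic states of given density, and the multiplier $v_\hbar$ is the Hohenberg--Kohn potential \cite{HK,Lieb}. Seidl \cite{Sei} and Seidl, Gori-Giorgi and Savin \cite{SGS} predicted the limits, as $\hbar\to0$, of both the energy and the potential. The limit problem was recognized as a multi-marginal transport problem in \cite{BDG,CFK1}. The convergence of the energy is a theorem of Cotar, Friesecke and Kl\"uppelberg \cite{CFK1,CFK2}, Bindini and De Pascale \cite{BDP} and Lewin \cite{Lew}. The second prediction is that $-v_\hbar$ tends to the Kantorovich potential. It is the reason for using the latter in Kohn--Sham computations \cite{MG}, but it has remained formal, see the survey \cite{FGG}. The only rigorous result we know of is one-dimensional and due to Carvalho Corso \cite{Cor}. The difficulty is that $v_\hbar$ is not given by a soft minimum and that fermions obey no maximum principle. Convexity of the energy only controls averages of $v_\hbar$ against test functions, and does not exclude oscillations or narrow peaks.

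\smallskip

We prove the second prediction in $\R^3$, for any number of electrons and the exact Coulomb interaction. Suppose that the density $\mu$ is positive and that the derivatives of $\log\mu$ of orders one to three are bounded, and let $\varphi$ be its Kantorovich potential. Theorems \ref{thm-lip} and \ref{thm-main} state that
\[
\sup_{0<\hbar\le1}\|v_\hbar\|_{W^{1,\infty}(\R^3)}<\infty,\qquad
\lim_{\hbar\to0}\|v_\hbar+\varphi\|_{L^\infty(\R^3)}=0,
\]
that $v_\hbar+\varphi=O(\sqrt\hbar)$ in $L^2_{\rm loc}$, and that $\nabla v_\hbar\to-\nabla\varphi$ in $L^p_{\rm loc}$ for $p<\infty$. If $\mu$ has cusps, the $L^2$ statement is unchanged and the others hold away from the cusps. Ground states are allowed to be mixed, which is unavoidable for general densities \cite{Lieb}. Our constants depend on $N$, our densities decay at most exponentially, and we do not claim that the rates are optimal.

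\smallskip

The soft minimum is replaced by the ground state energy $\lambda_\hbar(x)$ of $N-1$ electrons in the presence of a smeared charge at $x$. This function is Lipschitz, and we show that $v_\hbar+\lambda_\hbar=O(\hbar^{2/3})$. At length scale $\hbar^{2/3}$, the wave function conditioned on the position of one electron behaves like a stable harmonic map into the unit sphere of a Hilbert space. We estimate it by combining stability with Bochner's formula, an idea which goes back to Schoen and Uhlenbeck \cite{SU} and was used for eigenvalue optimization by Karpukhin and Stern \cite{KS}. The existence of $v_\hbar$ is usually assumed in this subject. The results available for quotation are one-dimensional (see \cite{Sut} and \cite[Remark 2.25]{LLO}), and in $\R^3$ non-interacting representability in $L^{3/2}+L^\infty$ can fail \cite{OAI}. To make our statements unconditional we include an existence proof, modelled on the open-closed argument of \cite{CL}.

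\smallskip

The system and its variational meaning are described in section \ref{sec-prel}. Section \ref{sec-loc} contains two local estimates for Hilbert-valued equations, and section \ref{sec-glob} solves the system for fixed $\hbar$. The uniform bounds are proved in section \ref{sec-unif} and the convergence theorem in section \ref{sec-conv}. Stability with respect to the density is the subject of section \ref{sec-furth}.

\section{Preliminaries}\label{sec-prel}

\subsection{Data and assumptions}

Fix $N\ge2$, a number $q\ge1$ of spin states and $\hbar\in(0,1]$, and set
\[
\HH_N:=\bigwedge^N L^2(\R^3;\mathbb C^q),\qquad c(x_1,\dots,x_N):=\sum_{i<j}\frac1{|x_i-x_j|}.
\]
A \emph{state} is a unit vector $\Psi=(\Psi_k)_k$ of $\HH_N\otimes\ell^2$. It represents the density matrix $\sum_k|\Psi_k\rangle\langle\Psi_k|$, and operators act on it componentwise. Summing over $k$ and the spins gives a symmetric probability density $|\Psi|^2$ on $\R^{3N}$, whose one-particle marginal we call the marginal of $\Psi$. The notation $\ps\cdot\cdot$ always stands for the real part of the scalar product, and $B_r:=B(0,r)$.

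Potentials are taken in the space $L^2_\ul$ of real functions such that $\|v\|_\ul:=\sup_z\|v\|_{L^2(B(z,1))}<\infty$. These are infinitesimally $\Delta$-bounded \cite[Theorem XIII.96]{RS}, and so is $c$ by Hardy's inequality. Hence
\[
H_v:=-\hbar^2\Delta+c+\sum_{i=1}^Nv(x_i)
\]
is self-adjoint on $\HH_N$, with domain $H^2\cap\HH_N$ and form domain $H^1\cap\HH_N$. Given a probability density $\mu$, the \emph{quantum multi-marginal Schr\"odinger system} asks for $v\in L^2_\ul$ and a state $\Psi$ such that
\begin{equation}\label{sys}
H_v\ge0,\qquad H_v\Psi=0,\qquad \Psi\text{ has marginal }\mu .
\end{equation}
The additive constant in $v$ is thus fixed by requiring the ground state energy to vanish.

We denote by $\PP_M$ the set of continuous positive probability densities such that
\begin{equation}\label{hyp}
\|\mu\|_{H^2(B)}\le M\inf_B\mu\quad\text{for every unit ball }B.
\end{equation}
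We say that $\mu\in\PP_M$ is \emph{regular} on an open set $\Omega$ if
\begin{equation}\label{reg}
|D^k\mu|\le M\mu\quad\text{a.e. on }\Omega,\quad k=1,2,3,
\end{equation}
and we put $\Omega_s:=\{z: B(z,s)\subset\Omega\}$. For instance, for suitable $M$, the normalized densities $e^{-\sqrt{1+|x|^2}}$ and $(1+|x|^2)^{-2}$ are regular on $\R^3$. A finite positive combination of functions $e^{-\alpha_j|x-z_j|}$ satisfies \eqref{hyp} and is regular outside any neighbourhood of the $z_j$.

Unless otherwise indicated, $C$ is a constant depending only on $N$ and $M$. Put $a:=\sqrt\mu$ and $b:=\Delta a/a$. Since $H^2\subset L^\infty\cap W^{1,4}$ locally, \eqref{hyp} gives
\begin{equation}\label{aloc}
C^{-1}a(z)\le a\le Ca(z)\ \text{ on }B(z,4),\qquad \|a\|_{H^2(B(z,4))}\le Ca(z).
\end{equation}
Covering the space by balls, we also get $\int|v|\mu\le C\|v\|_\ul$ and
\begin{equation}\label{aglob}
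\|b\|_\ul+\|a\|_{H^2}+\|\mu\|_{W^{2,1}}\le C .
\end{equation}

We shall view a state $\Psi\in H^2$ with marginal $\mu$ as the map $u(x):=\Psi(x,\cdot)$ with values in $\KK:=\mathbb C^q\otimes\HH_{N-1}\otimes\ell^2$. Then $u\in H^2(\R^3;\KK)$ is continuous, $|u|=a$, and $U:=u/a$ takes values in the unit sphere. Let $h:=-\hbar^2\Delta+v$ be the one-body operator, $A$ the analogue of $H_v$ for the particles $2,\dots,N$, and $W(x)$ the multiplication by $\sum_{j\ge2}|x-x_j|^{-1}$. The equation $H_v\Psi=0$ reads
\begin{equation}\label{equ}
(h+A+W(x))u=0 .
\end{equation}
Its pointwise scalar product with $U$ is the classical identity (see \cite{HO,LPS})
\begin{equation}\label{lps}
v=\hbar^2b-\hbar^2|\nabla U|^2-\ps U{(A+W)U}.
\end{equation}

\subsection{Variational interpretation}

The Coulomb transport problem is
\begin{equation}\label{ot}
\EE_0(\mu):=\min_{\gamma\in\Pi(\mu)}\int c\dd\gamma,
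\end{equation}
where $\Pi(\mu)$ consists of the probability measures on $\R^{3N}$ whose $N$ marginals equal $\mu$. A bounded continuous function $\psi$ is \emph{admissible} if $\sum_i\psi(x_i)\le c$ everywhere, in which case $N\int\psi\mu\le\EE_0(\mu)$. It is a \emph{Kantorovich potential} if equality holds. For the existence, regularity and behaviour at infinity of such potentials see \cite{BCD,Lel}; the facts we need will come out of our proofs.

The regularized problem defines Lieb's functional \cite{Lieb},
\begin{equation}\label{lieb}
\EE_\hbar(\mu):=\inf\Big\{\int\hbar^2|\nabla\Psi|^2+c|\Psi|^2\ :\ \Psi\text{ is a state with marginal }\mu\Big\}.
\end{equation}
Clearly $\EE_\hbar\ge\EE_0$. When $q\ge N$, \eqref{lieb} is \eqref{ot} penalized by the Fisher information of $\gamma$. If $H_v\ge0$ then $-N\int v\mu\le\EE_\hbar(\mu)$, and a solution of \eqref{sys} satisfies
\begin{equation}\label{dual}
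-N\int v\mu=\ps\Psi{H_0\Psi}=\EE_\hbar(\mu).
\end{equation}
So \eqref{sys} is the primal-dual optimality system of \eqref{lieb}. In the notation of chemistry, the adiabatic connection potential for $-\frac12\Delta+\alpha c$ is $\alpha v$ with $\hbar^2=1/(2\alpha)$, and $\hbar\to0$ is the strong-interaction limit $\alpha\to\infty$.

\section{Local regularity}\label{sec-loc}

In this section, $\KK$ is any separable Hilbert space, $Q\ge0$ is self-adjoint on $\KK$, $V\in L^2(B_3)$ is real and $u\in H^2(B_3;\KK)\cap L^2(B_3;D(Q))$. We set
\[
F:=(-\Delta+V+Q)u,\qquad a:=|u|,\qquad U:=u/a,
\]
and we assume the stability inequality
\begin{equation}\label{stab}
\int|\nabla\theta|^2+V\theta^2\ge0\quad\text{for all }\theta\in H^1_0(B_3),
\end{equation}
together with the bounds
\begin{equation}\label{data}
\begin{gathered}
a\ge1/\Lambda,\qquad\|a\|_{H^2(B_3)}\le\Lambda,\\
\int_{B_3}\ps Fu_+\le\Lambda,\qquad\|F\|_{L^2(B_2)}\le\Lambda\|u\|_{H^1(B_2)}.
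\end{gathered}
\end{equation}
Here constants depend on $\Lambda$ only, and not on $\KK$ or $Q$.

\begin{prop}\label{prop-l2}
Under \eqref{stab} and \eqref{data}, $\|V\|_{L^2(B_1)}+\|u\|_{H^2(B_1)}\le C$.
\end{prop}

\begin{proof}
Let $f:=|\nabla U|\in H^1$. From $|U|=1$ we have $\ps{\partial_iU}U=0$ and $\ps{\partial_{ij}U}U=-\ps{\partial_iU}{\partial_jU}$, so that
\begin{equation}\label{idV}
V=\frac{\Delta a}a-f^2-\ps U{QU}+\frac{\ps Fu}{a^2}.
\end{equation}
Insert this in \eqref{stab}, with a cutoff $\theta$ equal to $1$ on $B_2$. Since $Q\ge0$, we get $\|f\|_{L^2(B_2)}\le C$, whence $\|u\|_{H^1(B_2)}+\|F\|_{L^2(B_2)}\le C$.

The Dirichlet realization of $-\Delta+V$ and the operator $Q$ are nonnegative and act on different factors of $L^2(B_3)\otimes\KK$. For $\chi\in C_c^\infty(B_2)$, the joint spectral theorem gives
\[
\|(-\Delta+V)(\chi u)\|_{L^2}\le\|(-\Delta+V+Q)(\chi u)\|_{L^2}=\|\chi F-[\Delta,\chi]u\|_{L^2}.
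\]
Hence $g:=(-\Delta+V)u$ is bounded in $L^2(B_{7/4})$. Let $\tau:=\Delta U+f^2U$ be the part of $\Delta U$ orthogonal to $U$. The two components of $\Delta(aU)=VaU-g$ give
\begin{equation}\label{split}
V=-f^2+\frac{\Delta a+\ps gU}a,\qquad a|\tau|\le|g|+2f|\nabla a|.
\end{equation}

We now decompose $\partial_{ij}U$ in the same way. As $f\partial_if=\sum_j\ps{\partial_jU}{\partial_{ij}U}$, the parts orthogonal to $U$ contribute at least $|\nabla f|^2$ to $|\nabla^2U|^2$. The components along $U$ form a $3\times3$ matrix of trace $-f^2$. Therefore
\begin{equation}\label{kato}
|\nabla^2U|^2\ge|\nabla f|^2+\tfrac13f^4,\qquad|\Delta U|^2=f^4+|\tau|^2 .
\end{equation}
Let $0\le\chi\in C_c^\infty(B_{7/4})$ equal $1$ on $B_{3/2}$. Two integrations by parts, valid in $H^2$ by density, yield
\[
\int\chi^2|\nabla^2U|^2+2\chi f\,\nabla\chi\cdot\nabla f=\int\chi^2|\Delta U|^2+2\chi\sum_j\partial_j\chi\,\ps{\partial_jU}\tau .
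\]
Adding $\int f^2|\nabla\chi|^2$ to both sides and using \eqref{kato}, we find
\[
\int|\nabla(\chi f)|^2\le\frac23\int\chi^2f^4+\int(\chi|\tau|+f|\nabla\chi|)^2 .
\]
By \eqref{stab}, the left-hand side is at least $-\int V\chi^2f^2$. With \eqref{split} this gives
\[
\frac13\int\chi^2f^4\le C\int\chi^2f^2\big(|\Delta a|+|g|+|\nabla a|^2\big)+C .
\]
The term in parentheses is bounded in $L^2(B_{7/4})$, so $\|f\|_{L^4(B_{3/2})}\le C$. By \eqref{split}, $V$ and $\Delta u=Vu-g$ are bounded in $L^2(B_{3/2})$, and the interior $H^2$ estimate for the Laplacian ends the proof.
\end{proof}

In dimension three an $L^2$ potential is subcritical, so this bound can be improved.

\begin{prop}\label{prop-lip}
Assume in addition that $\|a\|_{W^{3,\infty}(B_1)}+\|F\|_{C^{1/10}(B_1)}\le\Lambda$. Then $Y:=(\nabla U,Q^{1/2}U)$ satisfies $\|Y\|_{W^{1,\infty}(B_{1/2})}\le C$.
\end{prop}

\begin{proof}
Put $P:=(Q+1)^{1/2}$, $\widetilde Y:=(\nabla u,Pu)$ and $S:=F+(1-V)u$. Then $(-\Delta+P^2)u=S$, and \eqref{idV} becomes
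\begin{equation}\label{idY}
a^2V=a\Delta a+|\nabla a|^2+a^2+\ps Fu-|\widetilde Y|^2 .
\end{equation}
The inverse of $-\Delta+P^2$ on $L^2(\R^3;\KK)$ is the convolution with $G(y):=e^{-|y|P}/(4\pi|y|)$. By the spectral theorem, $k:=(\nabla G,PG)$ satisfies, in operator norm,
\[
\|k(y)\|+|y|\,\|\nabla k(y)\|\le C|y|^{-2}e^{-|y|/2}.
\]
As for the gradient of the Newtonian kernel, convolution with $k$ therefore maps $L^2$ to $L^6$, $L^3$ to $L^8$ and $L^4$ to $C^{1/4}$. It also maps $C^{1/10}$ to $W^{1,\infty}$, in view of the formula
\[
\nabla(k*S)(y)=\int\nabla k(y-y')\big(S(y')-S(y)\big)\dd y',
\]
which is obtained by cutting $k$ off near the origin and passing to the limit.

For a cutoff $\chi$ supported in $B_1$ we have $\chi u=G*(\chi S-[\Delta,\chi]u)$. On a ball compactly contained in the interior of $\{\chi=1\}$, the difference $\widetilde Y-k*(\chi S)$ is thus bounded in $W^{1,\infty}$. We use this and \eqref{idY} alternately, on four decreasing balls between $B_1$ and $B_{1/2}$. Starting from Proposition \ref{prop-l2}, we obtain successive bounds for
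\[
\widetilde Y\in L^6,\quad V\in L^3,\quad\widetilde Y\in L^8,\quad V\in L^4,\quad\widetilde Y\in C^{1/4},\quad V\in C^{1/10},
\]
and finally for $\widetilde Y\in W^{1,\infty}(B_{1/2})$. The claim follows since $U=u/a$ and $\|Q^{1/2}P^{-1}\|\le1$.
\end{proof}

\section{Global solvability}\label{sec-glob}

Besides $\R^3$, we use the tori $\T_L:=\R^3/L\mathbb Z^3$, $L\ge20$, on which $|x-y|$ denotes the geodesic distance. The definitions of section \ref{sec-prel} carry over. The next two lemmas hold on $\R^3$ and on $\T_L$, with constants independent of $L$.

\begin{lem}\label{lem-one}
Let $\mu\in\PP_M$, $v\in L^2_\ul$ and $H_v\ge0$. Then $\int v\mu\ge-C$. If moreover $\int v\mu\le1$, then $h\ge-C_0$ with $C_0=C_0(N,M)\ge1$, and there is a unit vector $\Theta\in\HH_{N-1}$ with $\ps\Theta{(A+W(x))\Theta}\le C$ for all $x$.
\end{lem}

\begin{proof}
We use the Harriman orbitals, as in \cite{Lieb}. Let $\vartheta$ be the distribution function of the first coordinate under $\mu$, which is $C$-Lipschitz by \eqref{aglob}. The functions $e_k:=a\,e^{2\pi\mathrm ik\vartheta}$, $0\le k\le N$, are orthonormal and bounded in $H^1$, and $|e_k|^2=\mu$. Call $E$ their span.

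Let $f_1,\dots,f_N\in H^1$ be orthonormal, with $f_2,\dots,f_N\in E$, and form their Slater determinant with all spins equal. Its Coulomb energy is at most $C$ by Hardy's inequality, since every pair contains an element of $E$. So $H_v\ge0$ implies
\begin{equation}\label{slater}
\sum_{k=1}^N\ps{f_k}{hf_k}\ge-C .
\end{equation}
The choice $f_k=e_k$ gives the first claim. If $\int v\mu\le1$, the form of $h$ restricted to $E$ has trace at most $C$. By \eqref{slater}, the sum of its $N$ lowest eigenvalues is at least $-C$. Hence $h\le C$ on $E$. For an arbitrary normalized $f_1$, we can choose $f_2,\dots,f_N$ in $E\cap f_1^\perp$, and \eqref{slater} gives $\ps{f_1}{hf_1}\ge-C_0$. For $\Theta$, take the Slater determinant of $e_1,\dots,e_{N-1}$.
\end{proof}

A first use of Proposition \ref{prop-l2}, at the scale $\hbar^2$ of the Bohr radius, gives rough bounds.

\begin{lem}\label{lem-rough}
Let $v\in L^2_\ul$ with $H_v\ge0$, and let $\Psi\in H^2$ be a state with marginal $\mu\in\PP_M$. If $\|H_v\Psi\|\le\min(1,\Lambda\hbar a(z))$ at some point $z$, then
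\[
\|\hbar^2v(z+\hbar^2\cdot)\|_{L^2(B_1)}+\frac1{a(z)}\|u(z+\hbar^2\cdot)\|_{H^2(B_1)}\le C(N,M,\Lambda).
\]
\end{lem}

\begin{proof}
Since $N\int v\mu\le\ps\Psi{H_v\Psi}\le1$, Lemma \ref{lem-one} gives $h\ge-C_0$, and so $A\ge-(N-1)C_0$. Write $x=z+\hbar^2y$ and consider
\[
\tilde u(y):=\frac{u(x)}{a(z)},\qquad V(y):=\hbar^2(v(x)+C_0),\qquad Q:=\hbar^2(A+(N-1)C_0).
\]
Then \eqref{stab} holds, and $F=\hbar^2(NC_0-W)\tilde u+\hbar^2H_v\Psi/a(z)$. The last term has norm at most $\Lambda$ in $L^2(\mathrm dy)$. The operator $\hbar^2W\ge0$ is a sum of Coulomb potentials of unit charge in the variable $y$. Hence \eqref{data} follows from Hardy's inequality on $B_2$ and \eqref{aloc}, and Proposition \ref{prop-l2} applies.
\end{proof}

On $\T_L$, fix $\beta>0$. For $v\in L^2(\T_L)$, let $E_1\le E_2\le\dots$ be the eigenvalues of $H_v$ and $(\Phi_k)$ an orthonormal eigenbasis. The Gibbs state is $\Psi_v:=(\sqrt{p_k}\,\Phi_k)_k$, with $p_k:=e^{-\beta E_k}/\sum_le^{-\beta E_l}$. Its marginal $a_v^2$ does not change when a constant is added to $v$.

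\begin{lem}\label{lem-open}
The function $a_v$ is positive and belongs to $H^2$. If $v_n\rightharpoonup v$ in $L^2$, then $a_{v_n}\to a_v$ uniformly. The map $T(v):=\hbar^2\Delta a_v/a_v$ from $L^2/\R$ to itself has open range.
\end{lem}

\begin{proof}
In this proof constants may depend on all parameters. Uniformly on bounded subsets of $L^2$, we have
\begin{equation}\label{weyl}
C^{-1}k^{2/(3N)}-C\le E_k\le Ck^{2/(3N)},\qquad\|\Phi_k\|_{H^2}\le C(1+|E_k|).
\end{equation}
Thus $\Psi_v$ and $a_v^2$ are in $H^2$. If $a_v(z)=0$, all $\Phi_k$ vanish at $x_1=z$, and by density so does every element of $H^2\cap\HH_N$. This is false for a Slater determinant of plane waves, so $a_v>0$.

Integrating $\ps{\Psi_v}{H_v\Psi_v}$ in $x_2,\dots,x_N$ only, we obtain
\begin{multline}\label{compact}
a_v^2\,(T(v)-v)=-\hbar^2|\nabla a_v|^2\\
+\int\Big(\hbar^2|\nabla\Psi_v|^2+\Big(c+\sum_{j\ge2}v(x_j)\Big)|\Psi_v|^2-\ps{\Psi_v}{H_v\Psi_v}\Big)\dd x_2\cdots\mathrm dx_N .
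\end{multline}
Let $v_n\rightharpoonup v$. Functions bounded in $H^1$ have marginals bounded in $W^{1,3/2}$, which embeds compactly in $L^2$. So $H_{v_n}\to H_v$ in norm as forms on $H^1$, and the eigenvalues converge. Along a subsequence, the eigenfunctions converge weakly in $H^2$ to an eigenbasis of $H_v$. By \eqref{weyl}, $\Psi_{v_n}\to\Psi_v$ and $H_{v_n}\Psi_{v_n}\to H_v\Psi_v$ in $H^{7/4}$. The Sobolev embeddings in three and six variables then show that $a_{v_n}$ converges uniformly, that $\Psi_{v_n}$, $\nabla\Psi_{v_n}$ and $H_{v_n}\Psi_{v_n}$ converge in $L^4(\mathrm dx_1;L^2)$, and that the two-particle marginals converge in $L^2(\T_L^2)$. Every term on the right of \eqref{compact} therefore converges strongly in $L^2$. For $c$ we use Hardy's inequality in $x_2,\dots,x_N$, and for $v_n(x_j)$ the compactness of Hilbert--Schmidt operators. This proves that $T-\id$ is continuous and compact.

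Two positive normalized eigenfunctions of a Schr\"odinger operator on $\T_L$ coincide. So $T(v)$, known up to a constant, determines $a_v$. By the Gibbs variational principle, two Gibbs density matrices with the same marginal are equal \cite{Mer}, and their potentials then differ by a constant. Hence $T$ is injective. We conclude by Schauder's invariance of domain theorem \cite{GD}: in a Banach space, an injective, continuous and compact perturbation of the identity is open.
\end{proof}

\begin{prop}\label{prop-ex}
For $\mu\in\PP_M$ on $\R^3$ and $\hbar\in(0,1]$, there is exactly one $v=v_\hbar\in L^2_\ul$ for which \eqref{sys} holds with some state $\Psi$.
\end{prop}

\begin{proof}
Condition \eqref{hyp} is stable under positive sums. So $\mu^L:=\sum_{k\in\mathbb Z^3}\mu(\cdot+Lk)$ and $\mu_t:=(1-t)L^{-3}+t\mu^L$, $0\le t\le1$, belong to the class $\PP_M$ of $\T_L$. Suppose that $\Psi=\Psi_v$ has marginal $\mu_t$, and normalize $v$ by $\sum_ke^{-\beta E_k}=1$, so that $H_v\ge0$. Distinguishing the cases $p_k\ge k^{-4}$ and $p_k<k^{-4}$, we get
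\[
\beta^2\|H_v\Psi\|^2=\sum_kp_k\log^2p_k\le C\sum_kp_kk^{2/(3N)}\le C_{L,q}\|\Psi\|_{H^1}^2 .
\]
The last step is Ky Fan's inequality for $1-\Delta$, the $p_k$ being nonincreasing. Lemma \ref{lem-one} also gives $\hbar^2\|\nabla\Psi\|^2\le\|H_v\Psi\|+C$. We can thus fix $\beta$, depending on $L$ and $\hbar$ but not on $t$, so large that
\begin{equation}\label{gibbs}
\|\Psi\|_{H^1}\le C/\hbar,\qquad\|H_v\Psi\|\le1/L .
\end{equation}
Lemma \ref{lem-rough} now bounds $v$ in $L^2(\T_L)$ uniformly in $t$. By Lemma \ref{lem-open}, the set of $t$ for which $\mu_t$ is a Gibbs marginal is closed. It is also open, since $\Delta\sqrt{\mu_t}/\sqrt{\mu_t}$ is continuous in $t$ with values in $L^2$. It contains $0$ by translation invariance, hence it contains $1$.

Let $v^L$ be the potential obtained for $t=1$. Since $\mu^L\ge\mu$, Lemma \ref{lem-rough} applies with $\Lambda=1$ at any fixed $z\in\R^3$ once $L$ is large. A subsequence of $v^L$ therefore converges weakly in $L^2_{\rm loc}$ to some $v\in L^2_\ul$, and $H_v\ge0$ follows by testing on $C_c^\infty$. Represent the Gibbs state by the kernel $\sum_k\sqrt{p_k}\,\Phi_k(x)\otimes\overline{\Phi_k(x')}$ on $(-L/2,L/2)^{6N}$, with $L^2(\mathrm dx')$ in the role of $\ell^2$. These kernels are bounded in $H^1$ in all variables, and their $2N$ marginals tend to $\mu$ in $L^1$. By Rellich's theorem and tightness, a subsequence converges in $L^2$ to a state $\Psi\in H^1$ with marginal $\mu$. By \eqref{gibbs}, $H_v\Psi=0$ weakly, and \eqref{sys} follows.

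For uniqueness we argue as in \cite{HK,Lam}. If $(v',\Psi')$ is another solution, then $\ps\Psi{H_{v'}\Psi}+\ps{\Psi'}{H_v\Psi'}=0$, so $H_{v'}\Psi=0$. With $\eta:=v'-v$, this gives $\eta(x)u(x)=-\sum_{j\ge2}\eta(x_j)u(x)$ for a.e.\ $x$. Eigenvectors with distinct eigenvalues are orthogonal, whereas $u$ is continuous and does not vanish. So $\eta$ is locally constant, hence constant, hence zero.
\end{proof}

\section{Uniform estimates}\label{sec-unif}

From now on $\mu\in\PP_M$ is a density on $\R^3$ and $(v,\Psi)=(v_\hbar,\Psi_\hbar)$ solves \eqref{sys}. By \eqref{dual} and Lemma \ref{lem-one}, we can fix $C_1=C_1(N,M)\ge NC_0$ such that the bottom of the spectrum of $A+W(x)$ is at most $C_1$ for every $x$. Set $\delta:=1/(10NC_1)$. Choose a smooth radial function $w\le1/|x|$ with $w=1/|x|$ outside $B_\delta$ and $w\ge1/\delta$ on $B_\delta$. With $\sigma:=1/|x|-w\ge0$, split $W=W_\delta+Z$, where
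\[
W_\delta(x):=\sum_{j\ge2}w(x-x_j),\qquad Z(x):=\sum_{j\ge2}\sigma(x-x_j).
\]
Our substitute for the $c$-transform is
\begin{equation}\label{deflam}
\lambda(x)=\lambda_\hbar(x):=\inf\operatorname{spec}_{\HH_{N-1}}\big(A+W_\delta(x)\big).
\end{equation}
It satisfies $|\lambda|\le C_1$ and $|\nabla\lambda|\le C$. Moreover, by \eqref{lps},
\begin{equation}\label{omega}
\omega:=\hbar^2b-v-\lambda=\hbar^2|\nabla U|^2+\ps U{(A+W-\lambda)U}\ge0 .
\end{equation}
We have to show that $\omega$ is small. We first check that the Coulomb singularity is negligible.

\begin{lem}\label{lem-coll}
Let $\zeta:=\ps{Zu}u$. For all $k\ge1$, $z\in\R^3$ and $x,x'\in B(z,\delta)$,
\begin{gather*}
\|Zu\|_{C^{1/10}(B(z,\delta);\KK)}\le C_k\hbar^ka(z),\\
|\zeta(x)-\zeta(x')|\le C_k\hbar^ka(z)\big(a(z)|x-x'|+|u(x)-u(x')|\big).
\end{gather*}
\end{lem}

\begin{proof}
Let $n(x_1,x_2):=\|\Psi(x_1,x_2,\cdot)\|$. Since $h\ge-C_0$, the form inequality $H_v\ge c-NC_0$ holds on all $H^1$ functions, regardless of their symmetry. For a cutoff $\chi(x_1,x_2)$ supported in $\{|x_1-x_2|\le5\delta\}$, it follows that
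\[
\|\chi\Psi\|^2\le\ps{\chi\Psi}{H_v\chi\Psi}=\hbar^2\big\||\nabla\chi|\Psi\big\|^2 .
\]
We iterate this with $k$ nested cutoffs supported in $\{|x_1-z|\le2\}$. By \eqref{aloc}, the $L^2$ norm of $n$ on $\{|x_1-z|\le1,\ |x_1-x_2|\le4\delta\}$ is at most $C_k\hbar^ka(z)$.

Next, Kato's inequality and the bound $h\ge-C_0$ in the variables $x_3,\dots,x_N$ show that $n\in H^1(\R^6)$ satisfies
\[
-\hbar^2\Delta n\le\big(|v(x_1)|+|v(x_2)|+NC_0\big)n .
\]
After rescaling by $\hbar^2$ around any point, this becomes $-\Delta n\le(V_1(y_1)+V_2(y_2))n$, with $\|V_i\|_{L^2(B_1)}\le C$ by Lemma \ref{lem-rough}. The three-dimensional Sobolev inequality gives $\int V_i\theta^2\le\eps\int|\nabla\theta|^2+C\eps^{-3}\int\theta^2$ for $\theta\in H^1_0(B_1\times B_1)$. Moser's iteration thus bounds $n$ locally by $C$ times its $L^2$ norm on a slightly larger ball (see also \cite{AS}). Scaling back costs a factor $\hbar^{-6}$. As $k$ is arbitrary and $u$ is continuous,
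\begin{equation}\label{nsmall}
\bar n:=\sup_{x\in B(z,\delta)}\|n(x,\cdot)\|_{L^\infty(B(z,2\delta))}\le C_k\hbar^ka(z).
\end{equation}

The function $\sigma$ is supported in $\overline B_\delta$, belongs to $L^{5/2}\cap W^{1,1}$, and satisfies $\|\sigma(\cdot+y)-\sigma\|_{L^2}\le C|y|^{1/2}$. Consequently,
\[
|Z(x)u(x)|\le C\bar n,\qquad|(Z(x)-Z(x'))u(x')|\le C\bar n|x-x'|^{1/2}.
\]
H\"older's inequality in $x_j$, with $L^{10}$ interpolated between $L^2$ and $L^\infty$, also gives
\[
|Z(x)(u(x)-u(x'))|\le C\bar n^{4/5}|u(x)-u(x')|^{1/5}.
\]
We have $|u(x)-u(x')|\le C\hbar^{-1}a(z)|x-x'|^{1/2}$, by Lemma \ref{lem-rough} if $|x-x'|<\hbar^2$ and by \eqref{aloc} otherwise. This proves the first claim. For the second one, write
\begin{multline*}
\zeta(x)-\zeta(x')=\ps{(Z(x)-Z(x'))u(x)}{u(x')}\\
+\ps{Z(x)u(x)+Z(x')u(x')}{u(x)-u(x')},
\end{multline*}
and bound the first term by $C\|\nabla\sigma\|_{L^1}\bar n^2|x-x'|$.
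\end{proof}

The next lemma supplies the stability inequality. Repulsion keeps the other electrons away from $z$, so the Pauli principle does not prevent us from inserting an electron there.

\begin{lem}\label{lem-stab}
For $z\in\R^3$ and $\theta\in H^1_0(B(z,\delta))$ with $\int|\theta|^2=1$,
\begin{equation}\label{insert}
\ps\theta{h\theta}+\lambda(z)\ge-C\hbar^2-C\Big|\int(x-z)|\theta|^2\Big|-C\int|x-z|^2|\theta|^2 .
\end{equation}
In particular, with $C_2=C_2(N,M)$,
\begin{gather}
h+\lambda(z)+C_2\hbar^{2/3}\ge0\quad\text{on }H^1_0(B(z,\delta\hbar^{2/3})),\label{locstab}\\
h+\lambda\ge-C\hbar^{2/3}\quad\text{on }H^1(\R^3).\label{globstab}
\end{gather}
\end{lem}

\begin{proof}
Since $h$ and $\lambda$ are bounded below, we may assume that $\hbar$ is small. Let $P:=A+W_\delta(z)-\lambda(z)\ge0$, and pick a unit vector $\Theta\in\HH_{N-1}$ with $\ps\Theta{P\Theta}\le\hbar^2$. Take Lipschitz functions $\chi_1,\chi_2$ of $d:=\min_{j\ge2}|x_j-z|$ such that $\chi_1^2+\chi_2^2=1$, $\chi_1=0$ for $d\le2\delta$ and $\chi_2=0$ for $d\ge3\delta$. On functions supported in $\{d\le3\delta\}$, we have $P\ge1/(3\delta)-2C_1\ge1$. The IMS localization formula yields
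\[
\ps{\chi_1\Theta}{P\chi_1\Theta}+\|\chi_2\Theta\|^2\le C\hbar^2 .
\]
Hence $\Theta':=\chi_1\Theta/\|\chi_1\Theta\|$ satisfies $\ps{\Theta'}{P\Theta'}\le C\hbar^2$.

The $N$ terms in the antisymmetrization of $\theta\otimes\Theta'$ (with any spin for $\theta$) have disjoint supports, and $W=W_\delta$ on the support of $\theta\otimes\Theta'$. So $H_v\ge0$ gives
\[
0\le\ps\theta{h\theta}+\lambda(z)+C\hbar^2+\int|\theta(x)|^2\ps{\Theta'}{(W_\delta(x)-W_\delta(z))\Theta'}\dd x .
\]
A Taylor expansion of $w$ proves \eqref{insert}, and \eqref{locstab} is a special case. Finally, \eqref{globstab} follows from \eqref{locstab}, the Lipschitz bound on $\lambda$ and the IMS formula at scale $\delta\hbar^{2/3}$, whose error is $C\hbar^{2-4/3}$.
\end{proof}

Define the conditional mean gradient of the truncated interaction by
\[
p_\hbar(z):=\ps{U(z)}{\nabla W_\delta(z)U(z)},\qquad|p_\hbar|\le C .
\]

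\begin{thm}\label{thm-lip}
For $\mu\in\PP_M$ and $\hbar\in(0,1]$, we have $\|\lambda_\hbar\|_{W^{1,\infty}}\le C$ and
\begin{equation}\label{close2}
\|v_\hbar+\lambda_\hbar\|_\ul\le C\hbar^{2/3}.
\end{equation}
If $\mu$ is regular on $\Omega$, then $v_\hbar$ is locally Lipschitz on $\Omega$, and for $s>0$, a.e.\ on $\Omega_s$,
\begin{gather}
|v_\hbar+\lambda_\hbar|+\omega\le C_s\hbar^{2/3},\qquad|\nabla v_\hbar|\le C_s,\label{closeinf}\\
|\nabla v_\hbar+p_\hbar|\le C_s\big(\hbar^2+\hbar^{-1/3}\sqrt\omega\big),\label{force}
\end{gather}
where $C_s$ depends only on $N$, $M$ and $s$. In particular, if $\mu$ is regular on $\R^3$, then $\|v_\hbar\|_{W^{1,\infty}(\R^3)}\le C(N,M)$.
\end{thm}

\begin{proof}
Fix $\kappa\in(0,\delta/3]$, on which constants may depend. Put $r:=\kappa\hbar^{2/3}$ and $m:=r^2/\hbar^2=\kappa^3/r$. Given $z$, write $x=z+ry$, and set $\tilde u(y):=u(x)/a(z)$ and
\[
V(y):=m\big(v(x)+\lambda(z)+C_2\hbar^{2/3}\big),\qquad Q:=m\big(A+W_\delta(z)-\lambda(z)\big).
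\]
Then $Q\ge0$ by \eqref{deflam}, and \eqref{stab} holds by \eqref{locstab}. Equation \eqref{equ} becomes $(-\Delta_y+V+Q)\tilde u=F$, with
\[
F=m\big(C_2\hbar^{2/3}+W_\delta(z)-W_\delta(z+ry)\big)\tilde u-mZ\tilde u .
\]
Since $mr=\kappa^3$, the operator in the first term is bounded and Lipschitz in $y\in B_3$, uniformly in $\hbar$. The second term is bounded in $C^{1/10}(B_3)$ by Lemma \ref{lem-coll}. So $F$ is bounded, and \eqref{data} holds in view of \eqref{aloc}. Proposition \ref{prop-l2} gives $\|V\|_{L^2(B_1)}+\|\tilde u\|_{H^2(B_1)}\le C$. As $\lambda$ is Lipschitz,
\[
\int_{B(z,r)}|v+\lambda|^2\le C\hbar^{4/3}r^3 .
\]
Taking $\kappa=\delta/3$ and covering a unit ball by $Cr^{-3}$ such balls, we obtain \eqref{close2}.

Now let $z\in\Omega_s$ and $\kappa:=\min(\delta/3,s)$. Then $|\tilde u|$ is bounded in $W^{3,\infty}(B_1)$ by \eqref{reg}, and $F$ is bounded in $C^{1/10}(B_1)$ because $H^2\subset C^{1/2}$. By Proposition \ref{prop-lip}, $Y=(\nabla_yU,Q^{1/2}U)$ is bounded in $W^{1,\infty}(B_{1/2})$. On $B(z,r/2)$, identity \eqref{lps} reads
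\begin{equation}\label{key}
v(x)+\lambda(z)=\hbar^2b(x)-\frac{\zeta(x)}{\mu(x)}-\frac{|Y(y)|^2}m-\ps{U(x)}{(W_\delta(x)-W_\delta(z))U(x)}.
\end{equation}
We have $|\nabla_xU|\le C/r$. By \eqref{reg} and Lemma \ref{lem-coll}, the first two terms on the right are $O(\hbar^2)$ together with their gradients in $x$. The last two are $O(r)$, and their gradients in $x$ are bounded. This proves \eqref{closeinf}. If $v$ is differentiable at $z$, difference quotients in \eqref{key} give
\[
|\nabla v(z)+p_\hbar(z)|\le C\hbar^2+C|Y(0)| .
\]
Since $\zeta\ge0$, \eqref{key} at $x=z$ shows that $|Y(0)|^2\le m\,\omega(z)$, and \eqref{force} follows.
\end{proof}

\section{Convergence to the Kantorovich potential}\label{sec-conv}

Let $\theta_0\in C_c^\infty(B_1)$ be real and radial with $\int\theta_0^2=1$. Define $\theta_\hbar(x):=\ell^{-3/2}\theta_0(x/\ell)$ with $\ell:=\delta\sqrt\hbar/2$, and $\rho:=\theta_\hbar^2$. Mollifying $\lambda_\hbar$ by $\rho$ produces an almost optimal admissible function.

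\begin{lem}\label{lem-gap}
We have $\int\omega\mu\le C\hbar$. For a suitable $C_3=C_3(N,M)$, the function $\psi_\hbar:=\lambda_\hbar*\rho-C_3\hbar$ is admissible, and
\[
\|\psi_\hbar-\lambda_\hbar\|_{L^\infty}\le C\sqrt\hbar,\qquad N\int\psi_\hbar\mu\ge\EE_0(\mu)-C\hbar .
\]
\end{lem}

\begin{proof}
By \eqref{aglob} and the symmetry of $\rho$, we have $\hbar^2|b*\rho|\le C\hbar^{5/4}$ and $\|\mu-\mu*\rho\|_{L^1}\le C\hbar$. Taking $\theta=\theta_\hbar(\cdot-z)$ in \eqref{insert} gives $v*\rho+\lambda\ge-C\hbar$, so that $\omega*\rho\le C\hbar+\lambda-\lambda*\rho$. Since $\omega\ge0$, and $\mu\le C\mu*\rho$ by \eqref{aloc},
\[
\int\omega\mu\le C\int(\omega*\rho)\mu\le C\hbar+C\int\lambda\,(\mu-\mu*\rho)\le C\hbar .
\]

Suppose that the points $x_1,\dots,x_N$ are at mutual distances at least $\delta$. The functions $\theta_\hbar(\cdot-x_i)$ have disjoint supports, and by Newton's theorem their Slater determinant has Coulomb energy $c(x)$. From $H_v\ge0$ and \eqref{omega},
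\[
0\le C\hbar+c(x)+\sum_i(v*\rho)(x_i)\le C\hbar+c(x)-\sum_i(\lambda*\rho)(x_i).
\]
For all other configurations, $c\ge1/\delta\ge N\sup\lambda$. Thus $\psi_\hbar$ is admissible if $C_3$ is large. The uniform estimate holds because $\lambda$ is Lipschitz. Finally, $\lambda=\hbar^2b-v-\omega$ and \eqref{dual} give
\[
N\int\psi_\hbar\mu\ge N\int\lambda\mu-C\hbar\ge\EE_\hbar(\mu)-C\hbar\ge\EE_0(\mu)-C\hbar .\qedhere
\]
\end{proof}

The $\psi_\hbar$ are uniformly bounded and Lipschitz. By Lemma \ref{lem-gap}, any locally uniform limit point $\varphi$ as $\hbar\to0$ is a Lipschitz Kantorovich potential. Its uniqueness and a rate come from the next lemma. The use of Brascamp--Lieb and Pr\'ekopa--Leindler inequalities for such estimates is borrowed from the two-marginal theory \cite{DM,Del,CDV}.

\begin{lem}\label{lem-pl}
Let $\varphi$ be a Kantorovich potential and $\psi$ an admissible function, both bounded by $\Lambda$ in absolute value. For every $R>0$,
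\[
\|\varphi-\psi\|_{L^2(B_R)}^2\le C(N,\mu,\Lambda,R)\int(\varphi-\psi)\mu .
\]
In particular, the Kantorovich potential is unique.
\end{lem}

\begin{proof}
Let $\eps:=\int(\varphi-\psi)\mu\in[0,2\Lambda]$ and let $\gamma$ solve \eqref{ot}. Enlarging $R$, we may assume that $\gamma(B_R^N)\ge1/2$. Truncate the Coulomb potential as in section \ref{sec-unif}, now at radius $1/(N\Lambda)$. This gives a cost $\tilde c\le c$ with bounded second derivatives, for which $\varphi$ and $\psi$ are still admissible. Choose $\kappa>0$ such that
\[
\tilde c(x_1+y,x_2,\dots,x_N)+\tilde c(x_1-y,x_2,\dots,x_N)\le2\tilde c(x)+2\kappa|y|^2,
\]
and define the lower semicontinuous function
\[
\phi(x):=\sup_{y\in\R^3}\big\{\tfrac12\varphi(x+y)+\tfrac12\psi(x-y)-\kappa|y|^2\big\}.
\]
Then $\phi(x_1)+\frac12\sum_{j\ge2}(\varphi+\psi)(x_j)\le c(x)$. Integrating against $\gamma$, we see that $D:=\phi-\frac12(\varphi+\psi)$, which takes values in $[0,2\Lambda]$, satisfies $\int D\mu\le N\eps/2$.

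Let $\mathrm d\nu:=\mathbf 1_{B_R}e^{-\kappa|x|^2}\mathrm dx$, $I_\varphi:=\int e^\varphi\dd\nu$ and $I_\psi:=\int e^\psi\dd\nu$. Since $|x|^2+|y|^2=\frac12|x+y|^2+\frac12|x-y|^2$, the Pr\'ekopa--Leindler inequality applies. Together with $\nu\le C\mu$, it gives
\[
\sqrt{I_\varphi I_\psi}\le\int e^\phi\dd\nu\le\int e^{(\varphi+\psi)/2}\dd\nu+C\eps .
\]
It follows that $\int\big(e^{\varphi/2}I_\varphi^{-1/2}-e^{\psi/2}I_\psi^{-1/2}\big)^2\dd\nu\le C\eps$. Therefore $\|\varphi-\psi-k\|^2_{L^2(B_R)}\le C\eps$ with $k:=\log(I_\varphi/I_\psi)$.

It remains to estimate $k$. Since $\sum_i\varphi(x_i)=c$ holds $\gamma$-a.e., the function $\sum_i(\varphi-\psi)(x_i)$ is nonnegative $\gamma$-a.e., and its integral is $N\eps$. Integrating it over $B_R^N$, we find
\[
\tfrac12|k|\le\eps+\int_{B_R}|\varphi-\psi-k|\,\mu\le C\sqrt\eps .\qedhere
\]
\end{proof}

These estimates combine into our main theorem.

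\begin{thm}\label{thm-main}
Let $N\ge2$, $q\ge1$ and $\mu\in\PP_M$. Let $v_\hbar$ be the potential solving \eqref{sys} and $\varphi$ the Kantorovich potential of \eqref{ot}.
\begin{enumerate}
\item[(i)] $\|v_\hbar+\varphi\|_\ul\to0$ as $\hbar\to0$, and for all $R>0$ and $\hbar\in(0,1]$,
\[
\|v_\hbar+\varphi\|_{L^2(B_R)}\le C(N,\mu,R)\sqrt\hbar .
\]
\item[(ii)] If $\mu$ is regular on $\Omega$, then $v_\hbar\to-\varphi$ uniformly on $\Omega_s$ for every $s>0$, and $\nabla v_\hbar\to-\nabla\varphi$ in $L^p_{\rm loc}(\Omega)$ for every $p<\infty$. If $\Omega=\R^3$, the convergence of $v_\hbar$ is uniform on the whole space.
\end{enumerate}
\end{thm}

\begin{proof}
Lemmas \ref{lem-gap} and \ref{lem-pl} give $\|\lambda_\hbar-\varphi\|_{L^2(B_R)}\le C(N,\mu,R)\sqrt\hbar$. With \eqref{close2}, this is the rate in (i). Since the $\lambda_\hbar$ are uniformly Lipschitz, it also shows that $\lambda_\hbar\to\varphi$ locally uniformly.

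We claim that this convergence is uniform on $\R^3$. Let $c'$ be the Coulomb cost of $N-1$ points (zero if $N=2$), and set
\[
e:=\inf_{y_2,\dots,y_N}\Big\{c'(y)-\sum_{j\ge2}\varphi(y_j)\Big\}.
\]
As $\sum_i\varphi(x_i)=c$ almost everywhere for an optimal plan, $\varphi\ge e$ holds $\mu$-a.e., hence everywhere. Given $\eps>0$, fix $y$ with $c'(y)-\sum_j\varphi(y_j)<e+\eps$. We use the admissibility of $\varphi$ and $\psi_\hbar$ at $(x,y)$, and the fact that $\psi_\hbar(y_j)\to\varphi(y_j)$. This yields $R$ such that, for small $\hbar$,
\[
\varphi\le e+2\eps\quad\text{and}\quad\lambda_\hbar\le e+2\eps\quad\text{outside }B_R .
\]
With the local convergence, we get $\lambda_\hbar\le\varphi+2\eps$ on $\R^3$ for small $\hbar$. By \eqref{globstab}, it follows that
\[
A\ge c'-\sum_{j\ge2}\lambda_\hbar(x_j)-C\hbar^{2/3}\ge e-2N\eps
\]
for small $\hbar$. Since $W_\delta\ge0$, we deduce that $\lambda_\hbar\ge e-2N\eps\ge\varphi-2(N+1)\eps$ outside $B_R$. This proves the claim. By \eqref{close2} and \eqref{closeinf}, we obtain the rest of (i) and the uniform convergence in (ii).

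We turn to the gradients. By \eqref{force} and Lemma \ref{lem-gap}, $\nabla v_\hbar+p_\hbar=O(\hbar^{1/6})$ in $L^2_{\rm loc}(\Omega)$. For $z\in\Omega$, use $U(z)$ as a trial vector for $\lambda_\hbar(z+y)$. With \eqref{omega}, this gives
\[
\lambda_\hbar(z+y)\le\lambda_\hbar(z)+\omega(z)+p_\hbar(z)\cdot y+C|y|^2\quad\text{for all }y\in\R^3 .
\]
As $\omega(z)\to0$, every limit point of $p_\hbar(z)$ is a supergradient of $\varphi$ at $z$. So $p_\hbar\to\nabla\varphi$ a.e.\ on $\Omega$. The uniform bounds on $p_\hbar$ and $\nabla v_\hbar$ give convergence in $L^p_{\rm loc}(\Omega)$.
\end{proof}

\section{Further properties of the density-to-potential map}\label{sec-furth}

For the entropic system, \cite[Theorem 5.2]{CL} gives Lipschitz dependence on the marginals, with a constant that depends on the regularization. Theorem \ref{thm-lip} yields a H\"older estimate whose constant does not depend on $\hbar$, and for a weak distance between densities:
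\[
d(\mu,\mu'):=\sup\Big\{\int f\,(\mu-\mu')\ :\ \|f\|_{W^{1,\infty}}\le1\Big\}\le2 .
\]
We have not tried to optimize the exponent.

\begin{thm}\label{thm-stab}
Let $\mu,\mu'\in\PP_M$ be regular on $\R^3$, with potentials $v_\hbar,v'_\hbar$. For all $\hbar\in(0,1]$ and $R>0$,
\[
\osc_{B_R}\,(v_\hbar-v'_\hbar)\le C(N,M)\Big(1+\frac R{\inf_{B_R}\mu}\Big)\,d(\mu,\mu')^{1/12}.
\]
\end{thm}

\begin{proof}
Let $(v,\Psi)$ and $(v',\Psi')$ be the two solutions, $\eta:=v'-v$ and $d:=d(\mu,\mu')$, which we may assume positive. By Theorem \ref{thm-lip}, $\|\eta\|_{W^{1,\infty}}\le C$, so
\begin{equation}\label{gap}
0\le\ps\Psi{H_{v'}\Psi}\le\ps\Psi{H_{v'}\Psi}+\ps{\Psi'}{H_v\Psi'}=N\int\eta\,(\mu-\mu')\le Cd .
\end{equation}
Let $\xi$ be a compactly supported vector field with $\|\xi\|_{C^2}\le1$. For $|t|\le1/2$, put $g_t:=\id+t\xi$ and $J_t:=\det Dg_t$, and define a state $\Psi_t$ by
\[
\Psi_t(g_t(x_1),\dots,g_t(x_N)):=\Psi(x)\prod_iJ_t(x_i)^{-1/2}.
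\]
A change of variables gives
\begin{multline*}
\ps{\Psi_t}{H_v\Psi_t}=\hbar^2\sum_i\int\big|Dg_t(x_i)^{-T}\big(\nabla_i\Psi-\tfrac12\Psi\,\nabla\log J_t(x_i)\big)\big|^2\\
+\sum_{i<j}\int\frac{|\Psi|^2}{|g_t(x_i)-g_t(x_j)|}+N\int(v\circ g_t)\,\mu .
\end{multline*}
The second $t$-derivatives of the first two terms are bounded by $C(1+\ps\Psi{H_0\Psi})$, which is at most $C$ by \eqref{dual} and Lemma \ref{lem-one}. The derivative of the last term is $N\int\nabla v\cdot\big((\xi\mu/J_t)\circ g_t^{-1}\big)$. It is $C$-Lipschitz in $t$, because $|\nabla v|\le C$ and $\|\mu\|_{W^{1,1}}\le C$. The same holds with $v'$ in place of $v$.

A nonnegative function $E$ on $[-\frac12,\frac12]$, with $E(0)\le C$ and a $C$-Lipschitz derivative, satisfies $|E'(0)|\le C\sqrt{E(0)}$. We apply this to $\ps{\Psi_t}{H_v\Psi_t}$ and to $\ps{\Psi_t}{H_{v'}\Psi_t}$, and subtract. By \eqref{gap} and homogeneity,
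\[
\Big|\int\xi\cdot\nabla\eta\,\mu\Big|\le C\sqrt d\,\|\xi\|_{C^2}
\]
for every compactly supported $C^2$ field $\xi$. Let $\rho_s$ be a smooth radial mollifier of width $s\le1$, and take for $\xi$ a fixed unit vector times $\rho_s(\cdot-z)/\mu$. We obtain $|\nabla(\eta*\rho_s)(z)|\le Cs^{-5}\sqrt d/\mu(z)$. On the other hand $|\eta-\eta*\rho_s|\le Cs$. The choice $s=(d/2)^{1/12}$ gives the result.
\end{proof}

\end{document}
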